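\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathrm{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{f}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Lower bound for smooth values of a quadratic polynomial]
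{A lower bound for the number of smooth values of a quadratic polynomial and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be an irreducible quadratic polynomial with integer coefficients.
We bound from below the number of $n\leq x$ for which $f(n)$ is $y$-smooth, with $y$ as small as $\exp((\log x)^{3/4+o(1)})$.
When $u=\log x/\log y$ lies between $\log\log x$ and $(\log x)^{o(1)}$, the bound is $xu^{-(2+o(1))u}$, the size predicted by Martin's formula.
It follows that $n^2+1$ is $\exp((\log n)^{3/4+o(1)})$-smooth infinitely often.
We also find multiplicative relations among the shifts of a quadratic irrational, and arctangent relations, in very short intervals.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

\subsection{Statement of the main results}\label{sec:1.1}
Write $P^+(m)$ for the largest prime factor of $m$, and call $m$ \textit{$y$-smooth} when $P^+(m)\leq y$.
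For $f(t)\in\ZZ[t]$, let $\Psi_f(x,y)$ count the positive integers $n\leq x$ with $f(n)$ $y$-smooth.
In this paper $f$ is irreducible of degree two.
Martin's conjecture \cite{Martin} then predicts that
\begin{align}\label{eq:martin}
\Psi_f(x,x^{1/u})\sim\rho(2u)x
\end{align}
for fixed $u$, where $\rho$ is the Dickman function.
Recall that $\rho(2u)=u^{-(2+o(1))u}$ as $u\to\infty$.

Upper bounds are available in a wide range.
Sharpening the work of Timofeev \cite{Timofeev}, Mine \cite{Mine} gave an explicit form of the estimate
\begin{align}\label{eq:mine}
\Psi_f(x,x^{1/u})\ll xu^{-\lfloor u\rfloor},
\qquad 1\leq u\leq\frac{\sqrt{\log x}}{\log\log x}.
\end{align}
Much less is known about lower bounds, which are of two kinds.
Sieve methods give $\Psi_f(x,x^{\theta})\gg x$ when $\theta$ is large enough.
Dartyge, Martin and Tenenbaum \cite{DMT} allow any $\theta>1$.
For $f(t)=t^2+1$, Dartyge \cite{Dartyge} reached $\theta>149/179$, and Harman \cite{Harman08} reached $\theta>4/5$; see \cite{Harman24} for further progress.
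Small $\theta$ can be treated for almost all of the polynomials $t^2+h$ with $h\leq x^{2/3+\epsilon}$, as was noted by Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP}.

Results of the second kind come from identities.
Schinzel \cite{Schinzel} proved that certain quadratics take infinitely many $n^\epsilon$-smooth values, and Bober, Fretwell, Martin and Wooley \cite{BFMW} proved this for all quadratics.
The integers $n$ are the values of a polynomial of large degree $k$, so there are only about $x^{1/k}$ of them up to $x$.
The exponent $\epsilon$ is of order $1/\log\log k$, so these constructions do not go below $n^{c/\log\log\log n}$.

Our main result is a lower bound which holds when $u$ grows like a power of $\log x$.

\begin{theorem}\label{thm:1.1}
Let $f(t)\in\ZZ[t]$ be an irreducible quadratic polynomial.
There are constants $c,C>0$, depending only on $f$, such that
\begin{align*}
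\Psi_f(x,x^{1/u})
\geq\frac{x}{(\log x)^C}
\exp\left(-2u\log u-Cu\log\log(3u)-C\frac{u(\log u)^2}{\log\log x}\right)
\end{align*}
for all large $x$ and all $u$ with $3\leq u\leq c(\log x/\log\log x)^{1/4}$.
\end{theorem}

In the whole range the bound has the shape $x(\log x)^{-C}u^{-O(u)}$.
For fixed $u$ it is $\gg x(\log x)^{-C}$.
For moderately large $u$ it has the exponent predicted by \eqref{eq:martin}.

\begin{corollary}\label{cor:1.2}
If $x\to\infty$ and $\log\log x\leq u\leq(\log x)^{o(1)}$, then
\begin{align*}
\Psi_f(x,x^{1/u})\geq x\rho(2u)^{1+o(1)}.
\end{align*}
\end{corollary}

By \eqref{eq:mine}, the density of smooth values in this range therefore lies between $u^{-(2+o(1))u}$ and $u^{-(1+o(1))u}$.
We do not prove \eqref{eq:martin} itself.
The method does not give a positive proportion for fixed $u$, and it says nothing about higher degrees.

Section \ref{sec:2} states a variance estimate and splits the variance into two parts.
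These are bounded in Sections \ref{sec:3} and \ref{sec:4}.
Theorem \ref{thm:1.1} and its corollaries are deduced in Section \ref{sec:5}.

\subsection{Very smooth values and St\o rmer's problem}\label{sec:1.2}
St\o rmer \cite{Stormer} showed that $n^2+1$ is $y$-smooth for only finitely many $n$, and it is natural to ask how many such $n$ there are and how large they can be.
The largest admissible $u$ in Theorem \ref{thm:1.1} gives the following.

\begin{corollary}\label{cor:1.3}
Let $f$ be as in Theorem \ref{thm:1.1}.
There are infinitely many $n$ with
\begin{align*}
P^+(f(n))\leq\exp\left(C(\log n)^{3/4}(\log\log n)^{1/4}\right).
\end{align*}
For large $y$, the number of $n\geq1$ with $P^+(f(n))\leq y$ is at least
\begin{align*}
\exp\left(c(\log y)^{4/3}(\log\log y)^{-1/3}\right).
\end{align*}
Here $c,C>0$ depend only on $f$.
\end{corollary}

\subsection{Relations among $n+\alpha$ and among arctangents}\label{sec:1.3}
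In \cite{Mine}, upper bounds for $\Psi_f$ are used to show that many of the numbers $n+\alpha$, and many of the numbers $\arctan n$, are independent of the others.
These questions go back to Cassels \cite{Cassels} and Todd \cite{Todd}.
Lower bounds work in the opposite direction.
For quadratic $\alpha$, Dubickas \cite{Dubickas} proved that multiplicative relations among the $n+\alpha$ exist.
We find them among integers $n$ which are very close together.

\begin{corollary}\label{cor:1.4}
Let $\alpha$ be a quadratic irrational.
For all large $x$ there is an interval $I\subset[\sqrt x,2x]$ of length at most $\exp(C_\alpha(\log x)^{3/4}(\log\log x)^{1/4})$ such that the numbers $n+\alpha$ with $n\in I\cap\ZZ$ are multiplicatively dependent.
For $\alpha=i$, the numbers $\arctan n$ with $n\in I\cap\ZZ$ are moreover linearly dependent over $\mathbb{Q}$.
\end{corollary}

\section{Strategy and the initial estimates}\label{sec:2}
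A solution of $\det(w,v)=1$ in a suitable quadratic order splits a value of $f$ into the norms of $w$ and $v$.
For fixed $w$, the solutions $v$ lie on a line.
We show that a short segment of this line contains many smooth $v$, except for a set of $w$ which is much thinner than the set of smooth $w$.
The variance in question is a sum over pairs $v,v'$ with a small determinant $j$, subject to a congruence modulo $j$.
The main difficulty is to remove this congruence.

To do so, we require $v$ to have one prime factor $g$ of medium size and many tiny prime factors.
We exchange the medium primes of $v$ and $v'$, and multiply both elements by a common product of tiny primes.
The sum becomes a quadratic form on a graph which has large degree and small balls.
Inside a ball, divisibility by $g$ acts like random sampling, so a matrix Chernoff inequality bounds the form.

Several ideas are borrowed.
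The dispersion step resembles that of Duke, Friedlander and Iwaniec \cite{DFI}.
Dilation by small primes is due to Tao \cite{Tao}, and its spectral form to Helfgott--Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pilatte}.
The use of many interchangeable padding primes comes from \cite{OAI1}, graphs of primitive lattice vectors appear in \cite{OAI2}, and a similar passage to small shifts appears in \cite{OAI3}.
We use no theorem from these works.
The exchange of variables is familiar from the refutation of random formulas \cite{CGL}, and Lemma \ref{lem:3.2} is modelled on \cite{RV}.
Section \ref{sec:4} follows the method of Matom\"aki and Radziwi\l\l\ \cite{MR}, which was adapted to narrow sectors in \cite{JT}.
The new point is to separate two roles: the tiny primes supply only degree and locality, while all the cancellation comes from the medium primes.
This allows savings far beyond any power of $\log x$.

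From now on $x$ is large, $L=\log x$, $3\leq u\leq L^{1/4}$ and $y=x^{1/u}$.
Implied constants depend at most on $f$.

\subsection{The quadratic order}
Replacing $f(t)$ by $\pm f(t+t_0)$ changes $\Psi_f$ by $O(1)$.
We may thus assume that $f(t)=f_2t^2+f_1t+f_0$ has positive coefficients.
Let $\omega$ be a root of $t^2-f_1t+f_0f_2$.
We identify $\OO=\ZZ[\omega]$ with $\ZZ^2$ through the basis $1,\omega$, and write $\bar z$ for the conjugate and $\N z=z\bar z$.
Then
\begin{align}\label{eq:basic}
\bar zz'\in\ZZ+\det(z,z')\omega,
\qquad
\N(f_2n+\omega)=f_2f(n).
\end{align}
An element is \textit{primitive} if no rational prime divides it.
A product of two elements with coprime norms is primitive exactly when both factors are.
The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the operator norm of a matrix.

If $\omega$ is not real, put $\GG=\mathbb{C}^\times$, $\vartheta(z)=\arg z$ and $\sn=\sin$.
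Otherwise, let $\GG$ be the group of totally positive elements of $\OO\otimes\mathbb{R}$, and put $\vartheta(z)=\frac12\log(z/\bar z)$ and $\sn=\sinh$.
We call $\vartheta(z)$ the \textit{angle} of $z$.
In both cases $\omega\in\GG$, and there is a constant $c_f\neq0$ with
\begin{align}\label{eq:det}
\det(z,z')=c_f\sqrt{\N z\,\N z'}\,\sn\vartheta(z'/z)
\qquad(z,z'\in\GG).
\end{align}
The \textit{box} with center $z_0$ and radius $r$ is
\begin{align*}
\cD(z_0,r)=\{z\in\GG:|\log\N(z/z_0)|\leq r,\ |\vartheta(z/z_0)|\leq r\}.
\end{align*}
We fix $r_0=1/100$.
Derivatives on $\GG$ are taken with respect to $\log\N z$ and $\vartheta(z)$.
Multiplication by a unit of $\OO$ in $\GG$ moves any box to one of bounded angle.
In particular, a sector of angular width $1$ contains $O(Y)$ elements of norm at most $Y$.

By the prime ideal theorem for ray classes, we can fix a set $\Pi\subset\OO\cap\GG$ with the following properties.
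Its elements have bounded angles.
Their norms are distinct rational primes, dividing neither $f_0f_2$ nor the discriminant of $f$.
For large $t$, there are $\asymp t/\log t$ of these norms in $(t,2t]$.
Every product of elements of $\Pi$ is primitive.
For a finite set $\cS\subset\OO\cap\GG$, put $\delta(\cS)=\sum_{z\in\cS}1/\N z$.

\begin{lemma}\label{lem:2.1}
Let $x^{1/2}\leq Y\leq x$.
There is a set $\cS\subset\OO\cap\cD(z_0,r_0)$, with $Y/4\leq\N z_0\leq Y$ and $\vartheta(z_0)\ll1$, whose elements generate distinct ideals and are, up to units, products of elements of $\Pi$ with norms in $(y^{1/5},y]$.
It satisfies
\begin{align*}
\delta(\cS)\geq\delta_0:=L^{-3}\exp(-u\log u-C_0u\log\log(3u)),
\end{align*}
where $C_0$ depends only on $f$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/(2\log u)$, and let $\Pi'$ consist of the elements of $\Pi$ with norm in $(y^{1-\epsilon},y]$.
Then $\delta(\Pi')\asymp\epsilon$.
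Draw $\pi_1,\pi_2,\ldots$ independently from $\Pi'$ with probabilities proportional to $1/\N\pi$.
Stop at the first $m\geq0$ for which $Y'=Y/\N(\pi_1\cdots\pi_m)\leq y^{3/2}$.
Then $Y'>y^{1/2}$ and $m\leq u/(1-\epsilon)=u+O(u/\log u)$.
Some value of $m$ has probability at least $1/(3u)$, and the set $\cS'$ of the corresponding products satisfies $\delta(\cS')\geq\delta(\Pi')^m/(3u\,m!)$.

Multiply each of these products by any two elements of $\Pi$ with norms in $(\sqrt{Y'}/2,\sqrt{Y'}]$.
We obtain elements with norms in $(Y/4,Y]$, each at most $(m+2)^2$ times.
The sum of their reciprocal norms is $\gg\delta(\cS')(uL)^{-2}$.
After multiplication by units they lie in $O(1)$ boxes of bounded angle, and we keep the box with the largest contribution.
\end{proof}

\subsection{The weights}
Let $K$ be an integer with $1\leq K\leq L^{1/4}$, and put
\begin{gather*}
M=\lceil K^2L^{1/20}\rceil,\qquad Z=L^{3K},\qquad Z_1=Z^{C_1},\qquad P=Z_1^{C_2},\\
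T=L^{10M},\qquad H=L^{20M},\qquad G=L^{50M}.
\end{gather*}
The absolute constants $C_1,C_2\geq1$ are chosen in Section \ref{sec:4}.
Note that $2P\leq T^{1/10}$ and $\log G\leq L^{0.6}$, whereas $\log y\geq L^{3/4}$.

Choose a set $\cQ\subset\Pi$ of $2M$ elements with norms in an interval $(t,2t]$, where $t\asymp M\log M$.
These norms are less than $L$, so their product $Q$ is at most $L^{2M}$.
Call $z\in\OO$ \textit{free} if $(\N z,Q)=1$.
For $S\subset\cQ$, let $\pi_S$ be the product of the elements of $S$.

We now choose five sets, each lying in a box of radius $r_0$.
The centers are denoted by $a_0,p_0,g_0,w_0,b_0$ respectively.
\begin{itemize}
\item
$\cA$ consists of $\gg K^{-2}\binom{2M}{K}$ products $\pi_S$ with $|S|=K$.
This is possible because $O(K^2)$ boxes cover all such products.
\item
$\cP,\cG\subset\Pi$ have norms in $(P,2P]$ and $(G,2G]$, and $\delta(\cP),\delta(\cG)\gg1/L$.
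\item
$\cW=\bar\omega\cS$, where $\cS$ is given by Lemma \ref{lem:2.1} with $Y=x/(8f_0f_2T)$.
Put $W=\N w_0$, $v_0=Tw_0$ and $X=\N v_0=T^2W\asymp xT$.
\item
$\cB$ is given by Lemma \ref{lem:2.1} with $Y=Xy^{-1/10}/\N(a_0p_0g_0)$.
Put $s_0=v_0/(a_0p_0g_0b_0)$, so that $\N s_0\asymp y^{1/10}$.
\end{itemize}
Write $\delta=\delta(\cA)$ and $\Delta=\binom MK\delta$.
From $\binom nK\geq(n/K)^K$ and $\delta\asymp|\cA|/\N a_0$ we get, with some $C=C(f)$,
\begin{align}\label{eq:delta}
\delta\geq(CK\log L)^{-K}\geq L^{-K},
\qquad
L^{K/25}\leq\Delta\ll K^2\delta^2\N a_0.
\end{align}

Let $\varphi:\GG\to[0,1]$ be smooth with bounded derivatives, equal to $1$ on $\cD(s_0,6r_0)$ and zero outside $\cD(s_0,7r_0)$.
For free $z\in\OO\cap\GG$, define
\begin{align*}
\kappa^\sharp(z)=\sum_{b\in\cB,\ b\mid z}\varphi(z/b),
\qquad
\kappa^\flat(z)=\sum_{b\in\cB}\frac{\varphi(z/b)}{\N b},
\end{align*}
and let both vanish for other $z$.
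Put $\kappa=\kappa^\sharp-\kappa^\flat$ and
\begin{align*}
\beta_a(v)=\sum_{\substack{v=agpz\\ g\in\cG,\ p\in\cP}}\kappa(z),
\qquad
\beta=\sum_{a\in\cA}\beta_a.
\end{align*}
Define $\beta^\sharp$ and $\beta^\flat$ from $\kappa^\sharp$ and $\kappa^\flat$ in the same way.
Then $\beta^\sharp$ is supported on elements with $y$-smooth norm, and $\beta^\flat$ is a simple model for it.

At most one $b$ contributes to $\kappa^\sharp(z)$, because $\N(z/b)<y^{1/5}$.
Hence $\kappa^\sharp,\kappa^\flat\ll1$.
Moreover $v$ determines $a$, and leaves $O(L)$ choices for each of $g$ and $p$.
Thus $\beta^\sharp$, $\beta^\flat$ and $\sum_a|\beta_a|$ are $O(L^2)$.
They are supported in $\cD(v_0,11r_0)$.
Finally, put
\begin{align*}
F(w;\beta)=\sum_{\det(w,v)=1}\beta(v).
\end{align*}

\begin{proposition}\label{prop:2.2}
There are absolute constants $c_0,C_3>0$ such that, if $K\log L\leq c_0L/u^3$, then
\begin{align*}
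\sum_{w\in\OO\cap\cD(w_0,r_0)}F(w;\beta)^2\ll X\delta^2L^{C_3-K/C_3}.
\end{align*}
\end{proposition}

\subsection{Expansion of the square}
Fix a smooth $\phi:\mathbb{R}\to[0,1]$, supported in $[1/2,2]$ and equal to $1$ on $[2/3,3/2]$.
It is enough to bound
\begin{align*}
V=\sum_{w\in\OO}\phi(\N w/W)F(w;\beta)^2.
\end{align*}
By \eqref{eq:basic}, every $w$ which contributes has $\|w\|\ll\sqrt W$.
Expanding the square gives terms $\beta_a(v)\beta_{a'}(v')$ with $v'=v+jw$.
Here $j=\det(v',v)$, and $|j|\leq T$ because $j^2\N w=\N(v'-v)\leq X/2$.

Call the pair $a,a'$ \textit{admissible} if $a$ and $a'$ share fewer than $K/100$ primes.
For given $w$, the solutions $v$ divisible by $a$ differ by multiples of $(\N a)w$, so there are $O(T/\N a)$ of them.
For given $a$, at most $2^K\binom{2M}{K}(K/M)^{K/100}$ choices of $a'$ are inadmissible.
The inadmissible pairs therefore contribute $O(X\delta^2L^{4-K/3000})$.

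The terms with $|j|\leq2T/Z$ contribute $O(XL^4/Z)$.
At this cost we insert a factor $\chi(j/T)$.
Here $\chi:\mathbb{R}\to[0,1]$ is smooth and even, is supported in $1/Z\leq|t|\leq2$, equals $1$ for $2/Z\leq|t|\leq1$, and satisfies $\chi^{(r)}\ll_rZ^r$.

If $v,v'$ are primitive and $j=\det(v',v)\neq0$, then $v'\equiv\lambda v\pmod j$ for a unique $\lambda\in(\ZZ/j\ZZ)^\times$.
A pair with $j\neq0$ arises from some $w$ exactly when $v,v'$ are primitive and $\lambda=1$, and then $w=(v'-v)/j$.
We detect $\lambda=1$ by $|j|^{-1}\sum_{d\mid j}c_d(\lambda-1)$, where $c_d(\cdot)$ is the Ramanujan sum.
This gives
\begin{align}\label{eq:split}
V=\Sigma^++\Sigma^-+O(X\delta^2L^{4-K/3000}),
\end{align}
where
\begin{gather*}
\Sigma^+=\sum_{a,a'\text{ admissible}}\ \sum_{v,v'\text{ primitive}}
\beta_a(v)\beta_{a'}(v')\,\Omega(v,v')\sum_{d\mid j,\ d>Z}c_d(\lambda-1),\\
\Omega(v,v')=\frac{\chi(j/T)}{|j|}\,\phi\left(\frac{\N(v'-v)}{j^2W}\right),
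\end{gather*}
and $\Sigma^-$ is the same sum with $d\leq Z$.

\section{A dilation process}\label{sec:3}
In this section we estimate $\Sigma^+$, using only the size and the support of $\kappa$.
We have $\phi(t)=\int\phi'(\theta)\mathbf{1}[t\geq\theta]\,d\theta$.
So we fix $\theta\in[1/2,2]$ and consider the sum $\Sigma_\theta^+$ in which $\phi(t)$ is replaced by $\mathbf{1}[t\geq\theta]$.
Put $J=M-K$.

A \textit{site} is a primitive element $\eta=\pi_Sz$, where $S\subset\cQ$, $|S|=M$, $z$ is free, and $X/4\leq\N(a_0z)\leq4X$.
The set $S$ is determined by $\eta$.
An \textit{edge} $e$ from $\eta$ to a site $\eta'=\pi_{S'}z'$ is a set $D\subset S\cap S'$ with $|D|=J$ and the following two properties.
\begin{itemize}
\item
The elements $a=\pi_{S\setminus D}$ and $a'=\pi_{S'\setminus D}$ lie in $\cA$ and form an admissible pair.
\item
With $\zeta=\eta/\pi_D$ and $\zeta'=\eta'/\pi_D$, the integer $j=\det(\zeta',\zeta)$ satisfies $T/Z\leq|j|\leq2T$.
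\end{itemize}
Define the unit $\lambda_e$ by $\zeta'\equiv\lambda_e\zeta\pmod j$.
If $aa'$ has $m$ distinct prime factors, put
\begin{align*}
\epsilon_e=\chi(j/T)\binom{2J}{J}\binom{2M-m}{J}^{-1}\in[0,1].
\end{align*}
Let $\cM$ be the real symmetric matrix, indexed by the pairs $(\eta,g)$ of a site and an element of $\cG$, whose entry at $(\eta,g),(\eta',g')$ is
\begin{align}\label{eq:matrix}
\sum_{e:\eta\to\eta'}\epsilon_e\,
\mathbf{1}\left[\N(q\zeta'-q'\zeta)\geq\theta j^2qq'W\right]
\frac1{|j|}\sum_{d\mid j,\ d>Z}c_d(\lambda_eq-q').
\end{align}
Here and below, $q=\N g$ and $q'=\N g'$.
Call $(\eta,g)$ \textit{active} if $\bar g\mid\eta$, and let $A$ be the restriction of $\cM$ to the active pairs.
On these pairs define
\begin{align*}
\bv(\eta,g)=\sum_{\eta=\pi_S\bar gpz,\ p\in\cP}\kappa(z).
\end{align*}
We claim that
\begin{align}\label{eq:lift}
\Sigma_\theta^+=\binom{2J}{J}^{-1}\langle\bv,A\bv\rangle.
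\end{align}
Indeed, open $\beta_a$ and $\beta_{a'}$ by writing $v=g'apz$ and $v'=ga'p'z'$.
Put $\zeta=\bar gapz$ and $\zeta'=\bar g'a'p'z'$, so that
\begin{align*}
\bar g\bar g'v=q'\zeta,
\qquad
\bar g\bar g'v'=q\zeta'.
\end{align*}
It follows that $\det(\zeta',\zeta)=j$, that $\N(q\zeta'-q'\zeta)=qq'\N(v'-v)$, and that $\lambda\equiv\lambda_eq/q'\pmod j$.
A rational prime dividing $v$ or $\zeta$ divides $j$, and $g,g'$ are invertible modulo $j$.
Hence $v$ is primitive exactly when $\zeta$ is, and likewise for $v'$.
Now choose any $J$-element set $D\subset\cQ$ of primes not dividing $aa'$.
There are $\binom{2M-m}{J}$ choices, and each gives an edge from $\pi_D\zeta$ to $\pi_D\zeta'$.
Every term of $\langle\bv,A\bv\rangle$ arises exactly once in this way, which proves \eqref{eq:lift}.

\begin{lemma}\label{lem:3.1}
Put $\mu=L^{K/100}$.
The entries of $\cM$ are at most $\mu$ in absolute value.
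Every row has squared Euclidean norm $O(\mu\Delta GL)$.
Every finite principal submatrix has operator norm $O(\Delta GL^{2-2K})$.
\end{lemma}

\begin{proof}
If two sites are joined, then $|S\cap S'|=J+i$ with $i<K/100$.
So at most $\binom{J+i}{i}\leq\mu$ edges join them.
The function $k_j(n)=|j|^{-1}\sum_{d\mid j,\,d>Z}c_d(n)$ is $|j|^{-1}$ times a sum of distinct additive characters modulo $j$.
Thus $|k_j(n)|\leq1$ and $\sum_{n\bmod j}k_j(n)^2\leq1$.
The first assertion follows.

Fix $\eta$ and one of the $\binom MK$ choices of $D$.
Write $\bar\zeta\zeta'=n-j\omega$.
Since $\N\zeta\asymp\N\zeta'\asymp X$, we have $n\ll X$.
For given $j$, the element $\zeta'$ is determined modulo $\ZZ\zeta$, so
\begin{align}\label{eq:degree}
\#\{\text{edges from $\eta$ with a given $j$}\}\ll\binom MK.
\end{align}
The $\zeta'$ with $|j|\leq U$ lie in a symmetric parallelogram of area $O(U)$.
A symmetric convex set of area $O(U)$ contains $O(U/m+1)$ primitive vectors of a lattice of determinant $m$.
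Apply this to the lattices $a'\OO$.
For $U\geq T/Z$ we find $O(U\delta)$ possible $\zeta'$, and hence $\sum1/|j|\ll\Delta L$, summed over the edges from $\eta$.
By the Cauchy--Schwarz inequality, the squared norm of a row is at most
\begin{align*}
\mu\sum_e\sum_{G<n\leq2G}k_j(\lambda_eq-n)^2\ll\mu\sum_e\frac G{|j|}\ll\mu\Delta GL.
\end{align*}

The indicator in \eqref{eq:matrix} restricts $\log(q/q')$ to $O(1)$ intervals.
Distinct values of $\log(q/q')$ differ by $\gg G^{-2}$, so we may replace the indicator by a sum of $O(1)$ trapezoids with slopes $O(G^2)$.
It therefore equals $\int h_e(t)(q/q')^{it}\,dt$, where $h_e(t)\ll\min(1,|t|^{-1},G^2t^{-2})$.
This majorant has integral $O(L)$.

Let $\mathbf{x}$ be a finitely supported real vector.
In $\langle\mathbf{x},\cM\mathbf{x}\rangle$, insert this integral, open the Ramanujan sums, and use $2|z_1z_2|\leq|z_1|^2+|z_2|^2$.
Multiplication by $\lambda_e$ permutes the reduced residues modulo $d$.
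By \eqref{eq:degree}, the sum of $1/|j|$ over the edges from $\eta$ with $d\mid j$ is $O(\binom MKL/d)$.
Hence
\begin{align*}
\langle\mathbf{x},\cM\mathbf{x}\rangle
\ll\binom MK\frac{L^2}{Z}\,\sup_t\sum_\eta\sum_{d\leq2T}\sum_{\substack{c\bmod d\\(c,d)=1}}
\Bigg|\sum_{g\in\cG}\mathbf{x}(\eta,g)q^{it}e^{2\pi icq/d}\Bigg|^2.
\end{align*}
The norms $q$ are distinct integers and $T^2\leq G$.
By the large sieve, the triple sum is $O(G\|\mathbf{x}\|^2)$.
Finally $\binom MK/Z\leq\Delta L^{-2K}$ by \eqref{eq:delta}.
\end{proof}

We next view $\cM$ in local coordinates.
Consider the pairs $(\bn,g)$ with $\bn\in\ZZ^2$ primitive, $\|\bn\|\leq H$ and $g\in\cG$.
For $\gamma\in\SL_2(\ZZ)$, let $\cM_\gamma$ be the matrix on these pairs obtained from $\cM$ by putting $\eta=\gamma\bn$.
Its rows and columns are zero where $\gamma\bn$ is not a site.
Let $\bP_\gamma$ be the coordinate projection onto the pairs with $\bar g\mid\gamma\bn$.
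This condition says that $\bn$ lies modulo $q$ on the line $\gamma^{-1}(\bar g\OO)$.

Let $\bP$ be the random projection obtained when these lines are replaced by independent uniform random lines in $\mathbb{F}_q^2$, one for each $g\in\cG$.
Put $h=\lceil(\log G)/K\rceil$, and note that
\begin{align}\label{eq:entropy}
h\log G\ll K^3L^{1/10}(\log L)^2\ll L^{0.9}.
\end{align}

\begin{lemma}\label{lem:3.2}
There is $\Lambda\geq1$ with $\Lambda\ll\Delta L^{2-K/100}$ such that $\mathbb{E}\|\bP\cM_\gamma\bP\|^{2h}\leq\Lambda^{2h}$ for every $\gamma$.
\end{lemma}

\begin{proof}
Write $\bP=\sum_g\bP_g$ according to the second coordinate.
Since $H^2<q$, a line modulo $q$ contains at most two of our vectors, and these are $\pm\bn$.
Thus $\bP_g$ has rank at most $2$, and $\bP_g\cM_\gamma\bP_g=0$.
It follows that $\bP\cM_\gamma\bP$ is the average of $4\bP_I\cM_\gamma\bP_{\cG\setminus I}$ over all subsets $I\subset\cG$, where $\bP_I=\sum_{g\in I}\bP_g$.
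By convexity it suffices to treat a fixed $I$.

The matrix Chernoff inequality \cite[Section 5]{Tropp} states the following.
If $X_i$ are independent positive semidefinite $n\times n$ matrices with $\|X_i\|\leq R$, then
\begin{align*}
\mathbb{P}\left(\Big\|\sum X_i\Big\|\geq s\right)\leq n2^{-s/R}
\qquad\text{for }s\geq6\Big\|\sum\mathbb{E}X_i\Big\|.
\end{align*}
Let $B$ be a fixed matrix with $G^{O(1)}$ columns, and let $r(B)$ be the largest norm of its rows.
Take $X_g=B^{\mathsf T}\bP_gB$.
Each pair $(\bn,g)$ is selected with probability $1/(q+1)$, so
\begin{align}\label{eq:chernoff}
\|\bP_IB\|^2\leq6\|B\|^2/G+2L^2r(B)^2
\end{align}
outside an event of probability $G^{O(1)}2^{-L^2}$.

Apply \eqref{eq:chernoff} to $\cM_\gamma$ and to each of its columns.
Then condition on $\bP_I$, and apply it with $\cG\setminus I$ to $B=\cM_\gamma\bP_I$.
Outside an event of probability $G^{O(1)}2^{-L^2}$, we obtain
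\begin{align*}
\|\bP_I\cM_\gamma\bP_{\cG\setminus I}\|^2
\ll\frac{\|\cM_\gamma\|^2}{G^2}+\frac{L^2r(\cM_\gamma)^2}{G}+L^4\mu^2
\ll\Delta^2L^{4-K/50},
\end{align*}
by Lemma \ref{lem:3.1} and \eqref{eq:delta}.
The norm is always $G^{O(1)}$, so the exceptional event is negligible by \eqref{eq:entropy}.
\end{proof}

To return to arithmetic, we use the uniform lattice point count \cite[Theorem 3.2]{NS}.
It gives an absolute $\tau>0$ and a function $V(R)\asymp R^2$ such that, for large $R$,
\begin{align}\label{eq:NS}
\#\{\gamma\in\SL_2(\ZZ):\|\gamma\|<R,\ \gamma\equiv\gamma_0\bmod m\}
=\frac{V(R)}{|\SL_2(\ZZ/m\ZZ)|}+O(R^{2-\tau})
\end{align}
uniformly in $m\geq1$ and $\gamma_0\in\SL_2(\ZZ/m\ZZ)$.

\begin{proposition}\label{prop:3.3}
We have $\Sigma^+\ll X\delta^2L^{4-K/200}$.
\end{proposition}

\begin{proof}
We first show that only $G^{O(1)}$ distinct matrices $\cM_\gamma$ occur.
The class of $\gamma$ modulo $Q^2$ determines which $\gamma\bn$ have the form $\pi_Sz$ with $z$ free.
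It also determines the lattices $\gamma^{-1}(\pi_D\OO)$, and hence all $j$ and $\lambda_e$.
The remaining data are the truth values of $G^{O(1)}$ inequalities, each of which compares $\N(\gamma\mathbf{m})$ with a fixed number for a fixed $\mathbf{m}\in\ZZ^2$.
These inequalities are linear in the three coefficients of the form $\mathbf{m}\mapsto\N(\gamma\mathbf{m})$.
Since $n$ affine functions on $\mathbb{R}^3$ have $O(n^3)$ sign patterns, the claim follows.

Let $\cM_0$ be one of these matrices, and put $R^2=XL^{3M}$.
Expand the nonnegative quantity $\tr(\bP_\gamma\cM_0\bP_\gamma)^{2h}$ as a sum over closed walks.
The absolute values of the coefficients have sum $G^{O(h)}$, and each term depends only on $\gamma$ modulo a product of at most $2h$ primes $q$.
For uniform $\gamma$ modulo this product, the relevant lines are independent and uniform.
By \eqref{eq:NS}, \eqref{eq:entropy} and Lemma \ref{lem:3.2},
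\begin{align*}
\sum_{\|\gamma\|<R}\tr(\bP_\gamma\cM_0\bP_\gamma)^{2h}
\ll R^2\,\mathbb{E}\tr(\bP\cM_0\bP)^{2h}+G^{O(h)}R^{2-\tau}
\leq XG^{O(1)}\Lambda^{2h}.
\end{align*}
Summing over all $\cM_0$ and using positivity, we get
\begin{align}\label{eq:trace}
\sum_{\|\gamma\|<R}\tr(\bP_\gamma\cM_\gamma\bP_\gamma)^{2h}\leq XG^{O(1)}\Lambda^{2h}.
\end{align}

Now let $(\eta,g)$ lie in the support of $\bv$.
Then $\vartheta(\eta)\ll M$ and $\N\eta\ll XL^M$.
So there is $\gamma$ with first column $\eta$, $\|\gamma\|\ll\|\eta\|$ and $\|\gamma\|<R$.
By \eqref{eq:det}, each edge multiplies a site, up to sign, by an element of angle $O(T/X)$.
Hence every site $\eta'$ within $2h$ steps of $\eta$ satisfies
\begin{align*}
\det(\eta,\eta')\ll hTL^M,
\qquad
\|\eta'\|\ll L^M\|\eta\|,
\end{align*}
and therefore $\|\gamma^{-1}\eta'\|\leq H$.
Thus the row of $A^{2h}$ indexed by $(\eta,g)$ is a row of $(\bP_\gamma\cM_\gamma\bP_\gamma)^{2h}$.
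It has $G^{O(1)}$ nonzero entries, each bounded by the trace of that matrix.
Each $\gamma$ is used at most $|\cG|$ times, and $\bv\ll L$.
So \eqref{eq:trace} yields
\begin{align*}
\langle\bv,A^{2h}\bv\rangle\leq XG^{O(1)}\Lambda^{2h}.
\end{align*}

Counting the support of $\bv$ gives $\|\bv\|^2\ll N_0:=L^2\binom{2M}{M}X/\N a_0$, and $N_0\geq X$.
Restrict $A$ to the finitely many pairs within $2h$ steps of this support.
The spectral theorem and H\"older's inequality give
\begin{align*}
|\langle\bv,A\bv\rangle|
\leq\|\bv\|^{2-1/h}\langle\bv,A^{2h}\bv\rangle^{1/(2h)}
\ll N_0\Lambda G^{O(1/h)}\leq N_0\Lambda e^{O(K)}.
\end{align*}
Since $\binom{2M}{M}\leq4^K\binom{2J}{J}$, it follows from \eqref{eq:lift} and \eqref{eq:delta} that
\begin{align*}
\Sigma_\theta^+\ll e^{O(K)}\frac{X\Delta}{\N a_0}L^{4-K/100}\ll X\delta^2L^{4-K/200}
\end{align*}
uniformly in $\theta$.
\end{proof}

\section{Estimates in narrow sectors}\label{sec:4}
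We turn to $\Sigma^-$, assuming that $K\log L\leq c_0L/u^3$.
For $k\in\ZZ$ and $t\in\mathbb{R}$, put $\psi_k(z)=e^{ik\vartheta(z)}$ and $\psi_{k,t}(z)=\psi_k(z)(\N z)^{it}$.
These are characters of $\GG$.

\begin{lemma}\label{lem:4.1}
Let $|\alpha_z|\leq1$ be supported on elements of $\OO\cap\GG$ with norm at most $Y$ and angle in a given interval of length $1$.
Then, for $U,Y\geq1$,
\begin{align*}
\sum_{|k|\leq U}\Big|\sum_z\alpha_z\psi_k(z)\Big|^2\ll(U+Y)Y\log(2Y).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:det}, distinct angles differ by $\gg1/Y$.
The elements with a given angle are multiples of one primitive element $z_0$, and there are at most $\sqrt{Y/\N z_0}$ of them.
The large sieve gives the bound $O((U+Y)\sum_{z_0}Y/\N z_0)$, which suffices.
\end{proof}

\begin{lemma}\label{lem:4.2}
There is an absolute $c_1>0$ with the following property.
Let $Y\leq x^2$, and suppose that $E=E(Y):=\exp(c_1(\log Y)^3/L^2)$ is at least $L$.
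Let $\Phi$ be a smooth function supported in $\cD(z_0,1)$, where $\N z_0=Y$, with $|\Phi|\leq1$ and first derivatives $O(E)$.
Then, for $m\leq Y^{1/10}$, $|k|\leq x^2$ and $c\in\OO$,
\begin{align*}
\sum_{z\equiv c\bmod m}\Phi(z)\psi_k(z)
=\frac1{m^2}\int\Phi(z)\psi_k(z)\,dz+O\left(\frac Y{m^2E}\right).
\end{align*}
\end{lemma}

\begin{proof}
After multiplying by a unit, we may assume that $\vartheta(z_0)\ll1$.
Note that $E\leq Y^{4c_1}$.
If $|k|\leq Y^{1/5}$, a direct comparison of the sum with the integral proves the result.
Suppose that $|k|>Y^{1/5}$.
The integral is then $O(YE/|k|)=O(Y/E)$, and it remains to bound the sum.

Put $N=\sqrt Y/m\geq Y^{2/5}$ and $r_1=10\lceil\log|k|/\log N\rceil+1\leq L$.
The points lie on $O(N)$ lines $z=c'+mn$ with $n\in\ZZ$.
On such a line, the phase $\nu(n)=k\vartheta(c'+mn)/(2\pi)$ satisfies
\begin{align*}
\frac{|\nu^{(r)}(n)|}{r!}=\frac{|k|}{2\pi r}\left(\frac m{\sqrt{\N z}}\right)^r|\sn(r\vartheta(z))|.
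\end{align*}
Discard the points with $|\sn(r\vartheta(z))|<E^{-2}$ for some $r\leq r_1$.
They lie in $O(r_1^2)$ sectors of total angle $O(r_1E^{-2})$, so their number is $O(N^2/E)$.
What remains of each line consists of $O(r_1^2)$ intervals of length at most $N$.
After translating such an interval into $[N,2N]$, we have
\begin{align*}
\alpha^{-r^3}|k|\leq\frac{n^r|\nu^{(r)}(n)|}{r!}\leq\alpha^{r^3}|k|
\qquad(1\leq r\leq r_1)
\end{align*}
with $\alpha=E^4$.

Under these conditions, if $|k|\geq N^4$ and $(\log\alpha)(\log|k|)^2<10^{-3}(\log N)^3$, Vinogradov's estimate \cite[Lemma 4.1]{MRSTT} gives
\begin{align*}
\sum_ne^{2\pi i\nu(n)}\ll\alpha N\exp\left(-2^{-18}(\log N)^3/(\log|k|)^2\right)
\end{align*}
on every subinterval.
For small $c_1$, the hypothesis on $\alpha$ holds and this bound is $O(NE^{-4})$.
In the remaining case we have $N^{2/5}\leq|k|<N^4$.
We then use van der Corput's tests \cite[Theorems 5.9 and 5.13]{Titchmarsh}, with the second derivative for $|k|\leq N^{3/2}$ and the fifth derivative otherwise.
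They give $\alpha^{O(1)}N^{1-1/200}$, which is again $O(NE^{-4})$.
Partial summation costs a factor $E$, and there are $O(NE^2)$ intervals in all.
\end{proof}

\begin{lemma}\label{lem:4.3}
For a suitable absolute $C_2$, and for $c_0$ small in terms of $C_1$, we have
\begin{align*}
\sum_{|k|\leq X/\sqrt T}\Big|\sum_{v\equiv c\bmod d}\beta_a(v)\psi_{k,t}(v)\Big|^2\ll X^2Z_1^{-6}
\end{align*}
whenever $a\in\cA$, $c\in\OO$, $d\leq Z_1^2$ and $|t|\leq Z_1$.
\end{lemma}

\begin{proof}
Put $c_2=c_1/27$, so that $E(Y)\geq x^{c_2}$ for $Y\geq x^{1/3}$.
Let $\sigma=c_2/10$ and $C_2=20/\sigma$.
Split the variables $g,p,z$ in $\beta_a$ into classes modulo $d$.
There are at most $Z_1^{12}$ triples of classes.
For one triple, let $S_1(k),S_2(k),S_3(k)$ be the sums of $\psi_{k,t}(g)$, $\psi_{k,t}(p)$ and $\kappa(z)\psi_{k,t}(z)$ respectively.
It suffices to prove that
\begin{align}\label{eq:goal}
\sum_{|k|\leq X/\sqrt T}|S_1(k)S_2(k)S_3(k)|^2\ll X^2Z_1^{-30}.
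\end{align}

The product $S_1S_3$ has coefficients $O(L)$, supported on norms $O(X/P)$.
By Lemma \ref{lem:4.1}, the $k$ with $|S_2(k)|\leq P^{1-\sigma}$ contribute $O(X^2L^3P^{-2\sigma})$.
This is acceptable because $P^{2\sigma}=Z_1^{40}$.

Let $\cE$ be the set of the remaining $k$, and put $\ell=\lceil\log X/\log P\rceil$.
The power $S_2^\ell$ has coefficients at most $\ell!$, norms at most $(2P)^\ell$, and angles in an interval of length at most $\ell$.
Lemma \ref{lem:4.1} gives
\begin{align*}
|\cE|\ll\ell^2(\ell!)^24^\ell P^{2\sigma\ell}L\leq X^{3\sigma}\leq x^{c_2/2}.
\end{align*}

We now evaluate $S_3(k)$.
Its summation conditions are periodic modulo $dQ$, and every $b\in\cB$ is invertible modulo $dQ$.
In the part coming from $\kappa^\sharp$, write $z=bs$ and apply Lemma \ref{lem:4.2} to the sum over $s$, with $m=dQ$.
This is allowed since $dQ\leq T\leq(\N s_0)^{1/10}$, and since $E(\N s_0)\geq Z_1^{20}$ for small $c_0$.
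In the part coming from $\kappa^\flat$, apply the lemma to the sum over $z$.
For each $b$, the two main terms agree by the substitution $z=bs$.
The error in the sum over $s$ depends on $b$ only through its class modulo $d$.
With $X_0=\N(b_0s_0)$, we obtain
\begin{align*}
S_3(k)\ll\frac{\N s_0}{Z_1^{20}}\sum_{c'\bmod d}\Bigg|\sum_{\substack{b\in\cB\\ b\equiv c'\bmod d}}\psi_{k,t}(b)\Bigg|+X_0x^{-c_2}.
\end{align*}
Let $\Phi\geq0$ be a smooth bump function equal to $1$ on $\cD(b_0,r_0)$.
By the Hal\'asz--Montgomery inequality and Lemma \ref{lem:4.2}, for any $|\alpha_b|\leq1$,
\begin{align*}
\sum_{k\in\cE}\Big|\sum_{b\in\cB}\alpha_b\psi_k(b)\Big|^2
&\leq|\cB|\max_{k\in\cE}\sum_{k'\in\cE}\Big|\sum_z\Phi(z)\psi_{k-k'}(z)\Big|\\
&\ll(\N b_0)^2\max_{k\in\cE}\sum_{k'\in\cE}\left(\frac1{1+|k-k'|^2}+x^{-c_2}\right)
\ll(\N b_0)^2.
\end{align*}
Hence $\sum_{k\in\cE}|S_3(k)|^2\ll X_0^2(d^4Z_1^{-40}+x^{-c_2})$.
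As $S_1S_2\ll GP\ll X/X_0$, this proves \eqref{eq:goal}.
\end{proof}

\begin{proposition}\label{prop:4.4}
For a suitable absolute $C_1$, we have $\Sigma^-\ll X/Z$.
\end{proposition}

\begin{proof}
For primitive $v,v'$, the factor $\mathbf{1}[d\mid j]c_d(\lambda-1)$ depends only on $v$ and $v'$ modulo $d$.
At the cost of a factor $Z^{O(1)}$, we fix $a$, $a'$, $d\leq Z$ and the classes of $v,v'$ modulo $d$.
All exponents written $O(1)$ in this proof are absolute and independent of $C_1$.

Let $B(k,t)$ be the sum of $\beta_a(v)\psi_{k,t}(v)$ over the primitive $v$ in the chosen class, and define $B'(k,t)$ likewise for $v'$.
Detect primitivity by M\"obius inversion over the positive integers $m\mid v$.
Use Lemma \ref{lem:4.3} for $m\leq Z_1$, and Lemma \ref{lem:4.1} with $Y\asymp X/m^2$ for $m>Z_1$.
For $|t|\leq Z_1$, the triangle inequality gives
\begin{align}\label{eq:B}
\Bigg(\sum_{|k|\leq X/\sqrt T}|B(k,t)|^2\Bigg)^{1/2}
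\ll\frac X{Z_1^2}+L^3\sum_{Z_1<m\ll\sqrt X}\left(\frac X{mT^{1/4}}+\frac X{m^2}\right)
\ll\frac{XL^4}{Z_1}.
\end{align}

By \eqref{eq:det}, $T\Omega(v,v')$ is a smooth function of $\log(\N v/X)$, $\log(\N v'/X)$ and $(X/T)\vartheta(v'/v)$.
After inserting smooth cutoffs in the first two variables, it has bounded support, and its derivatives of order at most $6$ are $Z^{O(1)}$.
Take Fourier integrals in the first two variables and a Fourier series in $\vartheta(v'/v)$.
The sum to be estimated is then at most
\begin{align*}
\frac{Z^{O(1)}}X\sum_{k\in\ZZ}\iint\frac{|B(-k,t)B'(k,t')|\,dt\,dt'}{(1+t^2)(1+t'^2)(1+(kT/X)^2)}.
\end{align*}
We use \eqref{eq:B} when $|t|,|t'|\leq Z_1$ and $|k|\leq X/\sqrt T$.
Elsewhere we use Lemma \ref{lem:4.1} together with the decay of the weights.
Both ranges contribute $O(XZ^{O(1)}/Z_1)$, and it remains to take $C_1$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:2.2}]
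Insert Propositions \ref{prop:3.3} and \ref{prop:4.4} into \eqref{eq:split}, and note that $1/Z\leq\delta^2L^{-K}$ by \eqref{eq:delta}.
\end{proof}

\section{Proof of Theorem \ref{thm:1.1} and its corollaries}\label{sec:5}
We still need a lower bound for the model.

\begin{lemma}\label{lem:5.1}
All but $O(WT^{-1/2})$ elements $w\in\cW$ satisfy $F(w;\beta^\flat)\gg T\delta\delta_0L^{-2}$.
\end{lemma}

\begin{proof}
Each $w\in\cW$ is primitive.
Complete it to a matrix $\gamma=(w,w^*)\in\SL_2(\ZZ)$ with $\|\gamma\|\ll\sqrt W$.
For the integers $i$ with $T\leq i\leq(1+r_0/4)T$, the elements $v_i=w^*+iw$ lie in $\cD(v_0,2r_0)$.
Let $m(v)$ count the pairs $(a,p)\in\cA\times\cP$ for which $v/(ap)$ is a free element of $\OO$, and let $n(v)$ count the $g\in\cG$ dividing $v$.
By the choice of $\varphi$,
\begin{align*}
F(w;\beta^\flat)\geq\delta_0\sum_im(v_i)n(v_i).
\end{align*}

For a fixed pair $(a,p)$, the element $w$ is invertible modulo $Q\N p$.
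Hence the $i$ for which this pair is counted form a set of period $Q^2\N p\leq\sqrt T$ and of density
\begin{align*}
\frac1{\N(ap)}\prod_{\pi\in\cQ,\ \pi\mid a}\left(1-\frac1{\N\pi}\right)\prod_{\pi\in\cQ,\ \pi\nmid a}\left(1-\frac2{\N\pi}\right)\gg\frac1{\N(ap)}.
\end{align*}
Thus $\sum_im(v_i)\gg T\delta/L$.

Put $n_0=\sum_{g\in\cG}1/(\N g+1)\gg1/L$.
For any $\gamma\in\SL_2(\ZZ)$, define
\begin{align*}
\Xi(\gamma)=\sum_im(v_i)(n(v_i)-n_0).
\end{align*}
Suppose first that $\gamma$ is uniform modulo the product of all the moduli involved.
Then the $n(v_i)$ are independent of the $m(v_i)$, and have mean $n_0$ and variance at most $1$.
Their covariances are negative, since no $g$ divides two different $v_i$.
As $0\leq m(v_i)\leq P$, we get $\mathbb{E}\,\Xi^2\leq TP^2\leq T^{6/5}$.

The expansion of $\Xi^2$ involves $G^{O(1)}$ congruence conditions with moduli $G^{O(1)}$.
So \eqref{eq:NS} shows that $\sum_{\|\gamma\|\ll\sqrt W}\Xi(\gamma)^2\ll WT^{6/5}$.
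Hence $|\Xi(\gamma)|\leq T^{9/10}$ with $O(WT^{-3/5})$ exceptions.
Since $T^{9/10}=o(T\delta L^{-2})$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.1}]
Take
\begin{align*}
K=\left\lceil C_4\left(1+\frac{u\log u}{\log L}\right)\right\rceil,
\end{align*}
with $C_4=C_4(f)$ so large that $L^{C_3-K/C_3}\leq\delta_0^3L^{-5}$.
If $c$ is small enough, the hypothesis $u^4\log L\leq c^4L$ ensures that $K\leq L^{1/4}$ and $K\log L\leq c_0L/u^3$.

We have $|\cW|\gg\delta_0W$ and $T^{-1/2}=o(\delta_0)$.
Since $\beta^\flat\geq0$, Lemma \ref{lem:5.1} gives
\begin{align*}
\sum_{w\in\cW}F(w;\beta^\flat)\gg|\cW|T\delta\delta_0L^{-2}.
\end{align*}
On the other hand, Proposition \ref{prop:2.2} and the Cauchy--Schwarz inequality give
\begin{align*}
\sum_{w\in\cW}F(w;\beta)\ll\left(|\cW|WT^2\delta^2\delta_0^3L^{-5}\right)^{1/2}\ll|\cW|T\delta\delta_0L^{-5/2}.
\end{align*}
Recall that $\beta^\sharp=\beta^\flat+\beta\ll L^2$ and $WT\asymp x$.
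So there are $\gg x\delta\delta_0^2L^{-4}$ pairs $(w,v)$ with $w\in\cW$, $\det(w,v)=1$ and $\beta^\sharp(v)\neq0$.

For such a pair, \eqref{eq:basic} gives $\bar wv=m+\omega$ with $m\in\ZZ$.
This element lies in $\cD(TW,12r_0)$, so $0<m\leq x$.
It also lies in $\omega\OO=f_0f_2\ZZ+\omega\ZZ$, so $m=f_2n$ with $1\leq n\leq x$.
Then $f_2f(n)=\N w\,\N v$ is $y$-smooth.
The ideal generated by $m+\omega$ has at most $10u$ prime factors of norm exceeding $y^{1/5}$.
Hence each $n$ comes from at most $2^{10u}$ pairs, and
\begin{align*}
\Psi_f(x,y)\gg x\delta\delta_0^2L^{-4}2^{-10u}.
\end{align*}
Finally, \eqref{eq:delta} gives
\begin{align*}
\log\frac1\delta\ll\left(1+\frac{u\log u}{\log L}\right)(\log u+\log\log L)
\ll\log L+u+\frac{u(\log u)^2}{\log L}.
\end{align*}
The theorem now follows from the definition of $\delta_0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:1.2} and \ref{cor:1.3}]
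In the range of Corollary \ref{cor:1.2} we have $L^{-C}\geq e^{-Cu}$ and $\log u=o(\log L)$.
So the bound in Theorem \ref{thm:1.1} is $xu^{-(2+o(1))u}$, as required.

Next take $u=c(L/\log L)^{1/4}$.
Then $\log y\asymp L^{3/4}(\log L)^{1/4}$, and Theorem \ref{thm:1.1} gives
\begin{align}\label{eq:end}
\Psi_f(x,y)\geq x\exp(-O(L^{1/4}\log L))\geq x/\sqrt y.
\end{align}
Most of the integers counted exceed $\sqrt x$, which proves the first part of Corollary \ref{cor:1.3}.
Every large $y$ arises from some $x$, and then $L\asymp(\log y)^{4/3}(\log\log y)^{-1/3}$.
This proves the second part.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1.4}]
Let $f\in\ZZ[t]$ be the minimal polynomial of $-\alpha$, and take $y$ as in \eqref{eq:end}.
Some interval $I\subset[\sqrt x,2x]$ of length $y^2$ contains $\gg y^{3/2}$ integers $n$ with $f(n)$ $y$-smooth.
For these $n$, the number $n+\alpha$ is a unit at every prime ideal lying above a prime $p>y$.
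Such elements of $\mathbb{Q}(\alpha)$ form a finitely generated group of rank $O(y)$.
Hence there are at least two linearly independent integer vectors $(e_n)$ with $\prod_n(n+\alpha)^{e_n}=1$.

For $\alpha=i$, each of these vectors satisfies $\sum_ne_n\arctan n\in\frac\pi2\ZZ$.
A suitable nonzero integer combination of the two makes this sum vanish.
\end{proof}

\end{document}
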